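\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black,urlcolor=black]{hyperref}

\def\ve{\varepsilon}
\def\pa{\partial}
\def\dd{\mathrm{d}}
\def\ee{\mathrm{e}}
\def\E{\mathbf{E}}
\def\P{\mathbf{P}}
\def\Q{\mathbf{Q}}
\def\R{\mathbb{R}}
\def\H{\mathbb{H}}
\def\D{\mathbb{D}}
\def\EE{\mathcal{E}}
\def\FF{\mathcal{F}}
\def\LL{\mathcal{L}}
\def\U{\Upsilon}
\def\one{\mathbf{1}}
\def\SLE{\mathrm{SLE}}
\def\CLE{\mathrm{CLE}}
\def\Re{\mathrm{Re}\,}
\def\Im{\mathrm{Im}\,}
\newcommand\subsubsec[1]{\medskip\noindent\textbullet~\emph{#1.}~}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{eg*}{Example}
\theoremstyle{remark}
\newtheorem*{rmk*}{Remark}

\begin{document}

\title[The energy field of CLE and massive SLE]{The energy field of the conformal loop ensemble and massive SLE for $4<\kappa<16/3$}
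\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{conformal loop ensemble, energy field, martingale-observables, massive SLE}
\subjclass[2020]{Primary 60J67, 81T40; Secondary 82B27}

\begin{abstract}
We construct the energy field of the conformal loop ensemble for $4<\kappa<16/3$. This is the range of the critical random-cluster models with $2<q<4$, and it contains the three-state Potts model. The field is a conformally covariant random distribution of dimension $3\kappa/8-1$, obtained as the limit of signed counts of small loops. We compute its 2-point function and find the order of growth of its exponential moments. Weighting by its exponential gives massive versions of CLE and SLE which are conformally covariant, have the domain Markov property, and are equivalent to the critical laws. The construction starts from a screened Coulomb gas martingale-observable.
\end{abstract}

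\maketitle
\tableofcontents

\section{Introduction and results}

Soon after the work of Belavin, Polyakov, and Zamolodchikov \cite{BPZ}, Dotsenko and Fateev \cite{DF} treated the energy density of the critical $q$-state Potts model as a field degenerate at level two and wrote its correlation functions as Coulomb gas integrals. If $\sqrt q=-2\cos(4\pi/\kappa)$ with $4<\kappa<8$, then the scaling dimension of this field is
$$\Delta=\frac{3\kappa}8-1 .$$
The energy is conjugate to the temperature. Formally, one passes from the critical theory to the off-critical (massive) one by weighting with the exponential of the integrated energy.

The probabilistic counterpart of the critical theory is Sheffield's conformal loop ensemble $\CLE(\kappa)$ \cite{Sheffield}. See the recent preprint \cite{OpenAI} for the convergence of the random-cluster loops when $1\le q<4$. The magnetization field can be built from measures carried by the clusters, see \cite{CGN} for the Ising model. The energy is harder to locate among the loops. Duminil-Copin and Manolescu \cite{DCM} showed that for $q>1$ it is governed by a mixing rate, a small difference of two probabilities, and not by the four-arm probability. Liu, Wu, and Zhuang \cite{LWZ} proved that the mixing rate exponent of $\CLE(\kappa)$ equals $\Delta$. For the Ising model ($\Delta=1$), Garban and Kupiainen \cite{GK} proved that the near-critical limit is singular with respect to the critical one, which indicates that the energy is not a random distribution there. Near-critical percolation is singular as well \cite{NW}.

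For $q>2$ we have $\Delta<1$, and the predicted correlation $|z_1-z_2|^{-2\Delta}$ is locally integrable. This raises two problems. The first is to construct the energy as a random field and to decide whether it is a function of the loops. The second is to construct the corresponding \emph{massive SLE} in the sense of Makarov and Smirnov \cite{MaS}, that is, a conformally covariant perturbation of SLE with the domain Markov property, and to decide whether it is absolutely continuous. The off-critical curves understood so far come from massive harmonic or holomorphic functions (e.g., \cite{CW,Papon,Park}) or from the independence in percolation \cite{GPS}. To our knowledge, both problems have been open for every $q\in(2,4)$.

In this paper we solve both problems for all $q\in(2,4)$, i.e., for $4<\kappa<16/3$. Our starting point is the principle of Kang and Makarov \cite{KM} that Coulomb gas correlations on the Schottky double, with neutrality restored by background charges, are martingale-observables for SLE. With one screening charge this principle gives the conditional mean of the energy during an exploration of the loops. We recover the field from its conditional means. The main obstacle is that $\Delta$ exceeds the codimension
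$$\alpha=1-\frac\kappa8$$
of the curves, so that the conditional means are not locally integrable. They exist only because the two sides of a curve cancel each other, and we control the cancellation by Hadamard's variation formula.

All our results concern continuum objects. We do not prove that the lattice edge density or the near-critical lattice model converges to them.

\subsection{The energy field}

\subsubsec{Dobrushin domains and loops}
A \emph{Dobrushin domain} is a bounded simply-connected domain $D$ with two prime ends $p,p'$, one of the two boundary arcs being called wired and the other free. We allow $p=p'$; then the whole boundary is wired or the whole boundary is free. We write $\U(z)$ for the conformal radius of $D$ at $z$, $\theta(z)/\pi$ for the harmonic measure of the free arc, and $G(z_1,z_2)\sim-\log|z_1-z_2|$ for the Green's function. Area is denoted by $|\cdot|$ and $\dd z$.

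The law $\P_D$ is defined as follows. If $p=p'$, it is the nested $\CLE(\kappa)$ in $D$, which does not depend on $p$. If $p\ne p'$, we draw a chordal $\SLE(\kappa)$ from $p$ to $p'$ (the \emph{chord}) and then independent nested $\CLE(\kappa)$'s in the complementary components. In this case the chord, closed up by the free arc, is counted as a loop surrounding the points on its free side.

Let $U_1(z)\supset U_2(z)\supset\cdots$ be the components containing $z$ of the complements of the successive loops around $z$, and let $r_k(z)$ be the conformal radius of $U_k(z)$ at $z$. Put $\sigma_0=-1$ if the whole boundary is free and $\sigma_0=1$ otherwise. The sign $\sigma_k=(-1)^k\sigma_0$ records whether $U_k(z)$ is wired or free.

\subsubsec{Signed loop counts}
Choose a real function $\psi\in C_c^\infty(\R)$ with
\begin{equation}\label{eq: psi}
\int \ee^{-\alpha s}\psi(s)\,\dd s=0,\qquad
\int \ee^{-\Delta s}\psi(s)\,\dd s=-\frac{2\pi}{\kappa-2}\tan\frac{4\pi}\kappa .
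\end{equation}
We count wired minus free loops at scale $\ve$:
$$X_\ve(z)=\ve^{-\Delta}\sum_{k\ge1}\sigma_k\,\psi\Big(\log\frac{\ve}{r_k(z)}\Big),\qquad X_\ve(f)=\int_D f(z)X_\ve(z)\,\dd z .$$
The first condition in \eqref{eq: psi} removes a term of order $\ve^{\alpha-\Delta}$. The second one is a normalization.

\begin{thm}[Energy field]\label{main: field}
Let $4<\kappa<16/3$ and let $D$ be a Dobrushin domain.

\smallskip\noindent{\rm(a)} As $\ve\to0$, $\E\,X_\ve$ converges locally uniformly to $M=\U^{-\Delta}\cos\theta$.

\smallskip\noindent{\rm(b)} For each bounded measurable $f$ there is a random variable $\EE^\circ(f)$, which does not depend on $\psi$, such that for $\ve<1/2$
$$\big\|X_\ve(f)-\E\,X_\ve(f)-\EE^\circ(f)\big\|_{L^2}\le C(\kappa,D,\psi)\,\|f\|_\infty\,\ve^{1-\Delta}\log^2(1/\ve).$$

\noindent{\rm(c)} The field $\EE^\circ$ has a version which is a random distribution. If $\phi:D\to\tilde D$ is a conformal map of Dobrushin domains, and if $\tilde f$ and $f=|\phi'|^{2-\Delta}\tilde f\circ\phi$ are bounded, then the field of the image ensemble satisfies $\EE^\circ_{\tilde D}(\tilde f)=\EE^\circ_D(f)$ almost surely.
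\end{thm}

We call $\EE=M+\EE^\circ$ the \emph{energy field}. It is a measurable function of the loops. If $p=p'$, then it does not depend on $p$, and it changes sign when wired and free are exchanged.

\subsubsec{Correlation functions}
For $x\ge0$ let
\begin{equation}\label{eq: FH}
F(x)=\ee^{2\Delta x}\,{}_2F_1\Big(2-\frac{3\kappa}4,\,1-\frac\kappa4;\,2-\frac\kappa2;\,1-\ee^{-2x}\Big),\qquad H=\frac{F'}{2\Delta}.
\end{equation}
Subscripts $1,2$ will indicate evaluation at $z_1,z_2$.

\begin{thm}\label{main: 2pt}
Let $4<\kappa<16/3$. On bounded test functions with compact support, the second moment of $\EE$ has the kernel
$$\E\,\EE(z_1)\EE(z_2)=(\U_1\U_2)^{-\Delta}\big(F(G)\cos\theta_1\cos\theta_2+H(G)\sin\theta_1\sin\theta_2\big),$$
where $G=G(z_1,z_2)$.
\end{thm}

For $p=p'$ only $F$ remains. It is the identity conformal block of four fields degenerate at level two, see \cite{DF,GC}.

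\subsection{Massive CLE and massive SLE}
For a bounded measurable function $m$ on $D$ we set
$$Z_D(m)=\E\,\ee^{\EE^\circ(m)},\qquad \nu=\frac1{2-\Delta}=\frac8{24-3\kappa}.$$

\begin{thm}[Free energy]\label{main: Z}
Let $4<\kappa<16/3$. There are $c,C\in(0,\infty)$, depending only on $\kappa$, such that
$$\log Z_D(m)\le C\,|D|\,\|m\|_\infty^{2\nu}$$
for all $D$ and $m$, and $\log Z_D(m)\ge c\,|D|\,|m|^{2\nu}$ for all constants $m$ with $|m|\ge m_0(\kappa,D)$.
\end{thm}

We can therefore define the \emph{massive ensemble} by
$$\dd\P^m_D=Z_D(m)^{-1}\,\ee^{\EE^\circ(m)}\,\dd\P_D .$$
For $p\ne p'$, \emph{massive} $\SLE(\kappa)$ is the law of the chord under $\P^m_D$.

\begin{thm}\label{main: massive}
Let $4<\kappa<16/3$.

\smallskip\noindent{\rm(a)} {\rm(Absolute continuity)} The laws $\P^m_D$ and $\P_D$ are equivalent, and the density has moments of all real orders.

\smallskip\noindent{\rm(b)} {\rm(Conformal covariance)} A conformal map $\phi:D\to\tilde D$ carries $\P^m_D$ to $\P^{\tilde m}_{\tilde D}$ whenever $\tilde m$ and $m=|\phi'|^{1/\nu}\tilde m\circ\phi$ are bounded.

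\smallskip\noindent{\rm(c)} {\rm(Domain Markov property)} Run the chord, or any exploration of Subsection~\ref{ss: explorations}, up to a finite stopping time. Under $\P^m_D$, the configurations in the complementary Dobrushin domains $V$ are conditionally independent with laws $\P^{m|_V}_V$.
\end{thm}

\begin{eg*}[Three-state Potts model]
For $\kappa=24/5$ we have $\Delta=4/5$ and $\nu=5/6$. The free energy is of order $|m|^{5/3}$, and the hypergeometric function in \eqref{eq: FH} is ${}_2F_1(-\frac85,-\frac15;-\frac25;\cdot)$.
\end{eg*}

The restriction $\kappa<16/3$ is sharp for our construction: for $\kappa\ge16/3$ the variance of the approximating martingales diverges, see Proposition~\ref{threshold}.

\subsection{Related constructions}
Schramm and Sheffield \cite{SS} integrated a martingale-observable against a test function and computed the bracket by Hadamard's formula in order to couple SLE with the Gaussian free field. Lawler and Sheffield \cite{LS} integrated a positive observable to define the natural parametrization. Bounds on brackets are used in \cite{LRV} to obtain exponential moments in the sine-Gordon model. We borrow from all three. The diffusion and the hypergeometric functions in Subsection~\ref{ss: one point} are those of Schramm, Sheffield, and Wilson \cite{SSW}. Miller and Werner \cite{MW} have recently emphasized the reach of exploration martingales in exact computations for CLE.

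Closest in spirit is the theorem of Cahen, Garban, and Sep\'ulveda \cite{CGS} that the Ising magnetization field can be reconstructed from the nested $\CLE(3)$. The dimension $1/8$ of that field is again $3\kappa/8-1$, but for $\kappa<4$ one has $\Delta<\alpha$ and the obstacle described above is absent. Gamsa and Cardy \cite{GC} studied the same degenerate field non-rigorously as a twist operator. Jin, Sun, and Wu \cite{JSW} derive disc 2-point functions of CLE by a different method.

\section{Coulomb gas correlations and martingale-observables}

In this section we arrange the exploration of the loops along a single time axis and write down the 1-point and 2-point observables of the energy. Constants $c,C>0$ depend only on $\kappa$ unless we say otherwise.

\subsection{Explorations}\label{ss: explorations}
Let $4<\kappa<8$. We use the following facts about branching SLE. The construction is in \cite[Section~4]{Sheffield}; it relies on target invariance \cite{SW} and on the continuity and reversibility theorems of \cite{MS1,MS3}. For (b) see also \cite{SSW}.

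\smallskip\noindent(a) A Dobrushin domain carries a random tree of curves started at $p$. The branch aimed at an interior point is a radial $\SLE(\kappa,\kappa-6)$ with force point $p'$. Two branches agree until they disconnect their targets, and afterwards they are independent. While the force point differs from the tip, a branch evolves as a time-changed chordal $\SLE(\kappa)$ aimed at the force point. The curves almost surely miss a given point, so they have zero area. One side of each curve is wired and the other is free. If finitely many branches are run up to stopping times, then each complementary component is a Dobrushin domain, and the rest of the tree consists of conditionally independent trees in these domains.

\smallskip\noindent(b) The tree determines a configuration with law $\P_D$, and the subtrees in (a) determine the parts of it which lie in their domains. Follow the branch aimed at $z$, and let $\theta(z)$ be the angle of the current component of $z$. Let $\sigma(z)$ start at $\sigma_0$, become $-1$ whenever $\theta(z)$ hits $\pi$, and become $+1$ whenever $\theta(z)$ hits $0$. At the $k$-th change of $\sigma(z)$, the component of $z$ is $U_k(z)$.

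\smallskip
Fix a sequence $(w_n)$ in which each point of a countable dense subset of $D$ occurs infinitely often. During the time interval $[n-1,n]$ we continue the branch aimed at $w_n$ for one unit of radial Loewner time. We call this an \emph{exploration} and denote its filtration by $(\FF_t)$. We also allow an exploration to begin by following the chord, in capacity time, up to a finite stopping time.

Let $D_t(z)$ be the component of $z$ at time $t$, and let $\U_t,\theta_t,G_t$ be the quantities attached to it. We put $G_t(z_1,z_2)=0$ for points in different components. Off the curves, all three are continuous in $t$. Since the targets are dense, $\U_t(z)\downarrow0$ as $t\to\infty$, and hence $G_t(z_1,z_2)\downarrow0$ for $z_1\ne z_2$ by Beurling's estimate.

For $t\in[n-1,n)$ let $\phi_t$ map $D_t(w_n)$ onto $\D$, sending $w_n$ to $0$ and the tip to $1$. We put
$$P_t=\Re\frac{1+\phi_t}{1-\phi_t}\ \text{ in }D_t(w_n),\qquad P_t=0\ \text{ elsewhere.}$$
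There is a standard Brownian motion $B$, the same for all points, such that
\begin{gather}
\dd\log\U_t(z)=-P_t(z)^2\,\dd t,\qquad \dd G_t(z_1,z_2)=-P_t(z_1)P_t(z_2)\,\dd t,\label{eq: Hadamard}\\
\dd\theta_t(z)=\frac{\kappa-4}4\cot\theta_t(z)\,P_t(z)^2\,\dd t-\frac{\sqrt\kappa}2P_t(z)\,\dd B_t .\label{eq: theta}
\end{gather}
The equations \eqref{eq: Hadamard} are Hadamard's variation formula. To see \eqref{eq: theta}, note that all three equations keep their form under a time change which preserves $P^2\dd t$. While the force point differs from the tip, we may therefore use the chordal flow $\dd Z=2\,\dd t/Z\mp\sqrt\kappa\,\dd B$ in $(\H,0,\infty)$, for which
\begin{equation}\label{eq: chart}
P=\frac{2\,\Im Z}{|Z|^2},\qquad \theta=\arg Z\ \text{ or }\ \pi-\arg Z .
\end{equation}
(This also defines $P$ during an initial chordal stage.) It\^o's formula then gives \eqref{eq: theta}. The gap between the tip and the force point is of Bessel type with dimension $3-8/\kappa>1$. It spends zero time at $0$, and no reflection term appears.

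Thus in the time $-\log\U_t(z)$ the angle is a reflecting diffusion on $[0,\pi]$ with generator
$$\LL=\frac\kappa8\big(\pa_\theta^2+(1-\beta)\cot\theta\,\pa_\theta\big),\qquad \beta=\frac8\kappa-1 .$$
Note that $\alpha=\kappa\beta/8$, and that $\kappa<16/3$ is equivalent both to $\Delta<1$ and to $\beta>1/2$. We have
\begin{equation}\label{eq: L}
\LL\cos\theta=-\Delta\cos\theta,\qquad
\LL\sin^\rho\theta=\frac{\kappa\rho}8\big((\rho-\beta)\sin^{\rho-2}\theta\cos^2\theta-\sin^\rho\theta\big).
\end{equation}

We need one geometric identity. For two points of the active component write $s_j=\sin\theta_j$, $c_j=\cos\theta_j$, and $p_j=P_j/s_j$. If $s_1s_2\ne0$, then
\begin{equation}\label{eq: cosine}
\frac{p_1}{p_2}+\frac{p_2}{p_1}=2\big(c_1c_2+s_1s_2\coth G\big).
\end{equation}
Indeed, in the chart \eqref{eq: chart} we have $p_j=2/|Z_j|$ and
$$\coth G=\frac{|Z_1|^2+|Z_2|^2-2\,\Re Z_1\,\Re Z_2}{2\,\Im Z_1\,\Im Z_2}.$$

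\subsection{The screened vertex observable}
Let $a=\sqrt{2/\kappa}$ and $b=a(\kappa/4-1)$. In the formalism of \cite{KM}, a charge $e$ on the Schottky double has dimension $e^2/2-eb$, and charges $e,e'$ at $\zeta,\zeta'$ interact through $(\zeta-\zeta')^{ee'}$. Chordal SLE corresponds to the background charge $a\cdot p+(2b-a)\cdot p'$, and each additional divisor of total charge zero gives a martingale-observable. We take the divisor
$$-(a+b)\cdot z-(a+b)\cdot z^*+2(a+b)\cdot u ,$$
where $z^*$ is the mirror image of $z$. Its dimensions are $\Delta/2,\Delta/2,1$. In $(\H,0,\infty)$, with $z=x+iy$, the observable is a constant multiple of
$$y^{\kappa/8}\,|z|^{-1}\,u\,\big((u-z)(u-\bar z)\big)^{-\kappa/4}.$$
It is a $1$-form in $u$, and we integrate it over a Pochhammer contour around $z$ and $\bar z$. After the substitution $u=x+iyt$ the part which is odd in $t$ drops out. What remains is a multiple of $y^{-\Delta}x/|z|$.

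This leads to the process $M_t=\U_t^{-\Delta}\cos\theta_t$. By \eqref{eq: Hadamard}, \eqref{eq: theta}, and \eqref{eq: L} it is a local martingale for the whole exploration, and
\begin{equation}\label{eq: dM}
\dd M_t=\frac{\sqrt\kappa}2\,\U_t^{-\Delta}\sin\theta_t\,P_t\,\dd B_t .
\end{equation}

\begin{rmk*}
The eigenfunctions of the reflecting diffusion are the Gegenbauer polynomials in $\cos\theta$, and the eigenvalues of $-\LL$ are $\frac\kappa8n(n+1-\beta)=0,\ \Delta,\ \kappa-2,\ldots$ Since $\kappa-2>2$, the only non-constant observables of the form $\U^{-x}v(\theta)$ with $v$ continuous and $x<2$ are the multiples of $M$.
\end{rmk*}

\subsection{The 2-point observable}
From now on $4<\kappa<16/3$ unless stated otherwise. With two points and two screening charges, the Coulomb gas integrals become hypergeometric functions \cite{DF}, and the charge at $p$ contributes a quadratic polynomial. This suggests the following formula, which we verify directly.

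\begin{prop}\label{2pt MO}
For $z_1\ne z_2$, the process
$$N=(\U_1\U_2)^{-\Delta}\big(F(G)c_1c_2+H(G)s_1s_2\big)$$
is a continuous local martingale.
\end{prop}

\begin{proof}
The function $F$ is analytic on $[0,\infty)$, with $F(0)=1$ and $H(0)=0$. In the variable $x$, the hypergeometric equation for \eqref{eq: FH} reads
\begin{equation}\label{eq: ODE}
F'=2\Delta H,\qquad H'=\frac\kappa4F+\frac{\kappa-4}2\,H\coth x .
\end{equation}
After the points are separated we have $N=M_1M_2$ and $P_1P_2=0$, so there is no drift. Consider the time before separation. By \eqref{eq: L} the drift of $\U^{-\Delta}\sin\theta$ is $\frac{\kappa-4}4\U^{-\Delta}P^2/\sin\theta$. Hence the drift of $N$ is $(\U_1\U_2)^{-\Delta}P_1P_2$ times
$$\frac\kappa4\big(Fs_1s_2+Hc_1c_2\big)+\frac{\kappa-4}4H\Big(\frac{p_1}{p_2}+\frac{p_2}{p_1}\Big)-F'c_1c_2-H's_1s_2 .$$
We substitute \eqref{eq: cosine}. The coefficients of $c_1c_2$ and $s_1s_2$ then vanish by \eqref{eq: ODE}.
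\end{proof}

\section{Construction of the energy field}

In this section we define $\EE^\circ$ as a stochastic integral and derive its Markov property and its 2-point function. Everything rests on a deterministic bound for its bracket. The identification with the limit of loop counts is carried out in the next section.

\subsection{A consequence of Hadamard's formula}
For $r>0$ let
$$\tau_r(z)=\inf\{t:\U_t(z)\le r\},\qquad I_r(t)=\int_D P_t(z)\,\one\{\U_t(z)\le r\}\,\dd z .$$

\begin{lem}\label{bracket}
For $4<\kappa<8$, almost surely $\int_0^\infty I_r(t)^2\,\dd t\le Cr^2|D|$.
\end{lem}

\begin{proof}
We first note that in every bounded simply-connected domain $V$
\begin{equation}\label{eq: occupation}
\int_{\{w\in V:\ \mathrm{dist}(w,\pa V)\le r\}}G_V(z,w)\,\dd w\le Cr^2\qquad(z\in V).
\end{equation}
The integral is $\pi$ times the expected time that Brownian motion spends in this set before it leaves $V$. Started at a point $w$ of the set, Brownian motion closes a loop around the disc $B(w,2r)$ within time $r^2$ with a universal positive probability. On this event it leaves $V$. The strong Markov property now gives \eqref{eq: occupation}.

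Write $\tau=\tau_r$. By \eqref{eq: Hadamard} and symmetry,
$$\int_0^\infty I_r^2\,\dd t=\iint G_{\tau(z)\vee\tau(w)}(z,w)\,\dd z\,\dd w
\le2\int_D\dd z\int_{\{\tau(w)\le\tau(z)\}}G_{\tau(z)}(z,w)\,\dd w .$$
Only points of $V=D_{\tau(z)}(z)$ contribute to the inner integral, and they satisfy $\mathrm{dist}(w,\pa V)\le\U_{\tau(z)}(w)\le r$. We apply \eqref{eq: occupation}.
\end{proof}

We split $\{\U_t\le r\}$ according to the scales $r\ee^{-j}$, $j\ge0$, and use Minkowski's inequality. Since $\Delta<1$, the lemma gives
\begin{equation}\label{eq: bracket}
\int_0^\infty\Big(\int_D\U_t^{-\Delta}\,\one\{\U_t\le r\}\,P_t\,\dd z\Big)^2\dd t\le Cr^{2-2\Delta}|D| .
\end{equation}
For $r=|D|^{1/2}$ the indicator equals one, because $\pi\U^2\le|D|$.

\subsection{Definition and Markov property}
For a bounded measurable $f$ we define
\begin{equation}\label{eq: def}
\EE^\circ(f)=\int_0^\infty h_t(f)\,\dd B_t,\qquad h_t(f)=\frac{\sqrt\kappa}2\int_Df\,\U_t^{-\Delta}\sin\theta_t\,P_t\,\dd z .
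\end{equation}
By \eqref{eq: bracket}, the bracket of this integral is at most $C\|f\|_\infty^2|D|^{2-\Delta}$. We also put
$$\EE^\circ_r(f)=\int_Df(z)\big(M_{\tau_r(z)}(z)-M_0(z)\big)\,\dd z .$$
The integrand is zero if $\U_0(z)\le r$, and otherwise $|M|\le r^{-\Delta}$ up to time $\tau_r(z)$. By \eqref{eq: dM} and the stochastic Fubini theorem, $\EE^\circ_r(f)$ is given by \eqref{eq: def} with the area integral restricted to $\{\U_t>r\}$. Thus, with $\langle\cdot\rangle$ denoting the total bracket,
\begin{equation}\label{eq: split}
|\EE^\circ_r(f)|\le2\|f\|_\infty r^{-\Delta}|D|,\qquad
\big\langle\EE^\circ(f)-\EE^\circ_r(f)\big\rangle\le C\|f\|^2_\infty r^{2-2\Delta}|D| .
\end{equation}
In particular, $\EE^\circ_r(f)\to\EE^\circ(f)$ in $L^2$ as $r\to0$. Since $\EE^\circ_r(f)$ depends only on the tree, $\EE^\circ(f)$ does not depend on the order of the exploration.

\begin{prop}\label{Markov}
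Let $T$ be a finite stopping time, and let $V$ run over the components at time $T$. Then
$$\EE^\circ_D(f)=\int_0^Th_t(f)\,\dd B_t+\sum_V\EE^\circ_V(f|_V),$$
where $\EE^\circ_V$ is the field of the subtree in $V$ and the sum converges in $L^2$.
\end{prop}

\begin{proof}
We split $M_{\tau_r}-M_0$ at the time $\tau_r\wedge T$:
$$\EE^\circ_r(f)=\int_Df\,(M_{\tau_r\wedge T}-M_0)\,\dd z+\sum_V\EE^\circ_{V,r}(f|_V).$$
The first term tends to $\int_0^Th_t(f)\,\dd B_t$ by \eqref{eq: bracket}. Given $\FF_T$, the differences $\EE^\circ_V(f|_V)-\EE^\circ_{V,r}(f|_V)$ are independent and centered. By \eqref{eq: split} their variances add up to at most $C\|f\|_\infty^2r^{2-2\Delta}|D|$. It remains to let $r\to0$.
\end{proof}

\subsection{The 2-point function}

\begin{proof}[Proof of Theorem~\ref{main: 2pt}]
We prove the formula for the field \eqref{eq: def}. Let
$$A_t=\int_t^\infty(\U_1\U_2)^{-\Delta}P_1P_2\,\dd t' .$$
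By \eqref{eq: bracket}, $\E\,A_0$ is integrable over $D\times D$. By It\^o's isometry and Fubini's theorem, $\EE^\circ$ has the covariance kernel $\E\langle M_1,M_2\rangle_\infty$.

Fix $z_1\ne z_2$ with $\E\,A_0<\infty$, and put $W=N-M_1M_2$. By Proposition~\ref{2pt MO}, $W+\langle M_1,M_2\rangle$ is a local martingale, and $\langle M_1,M_2\rangle$ is increasing by \eqref{eq: dM}. We have $F(0)=1$, $H(0)=0$, and $G_t\le G_0$. So there is a constant $C'$, depending on $G_0$, such that
$$|W_t|\le C'(\U_1\U_2)_t^{-\Delta}\,G_t\le C'A_t .$$
In the last step we used that $G_t=\int_t^\infty P_1P_2\,\dd t'$ and that $\U$ decreases.

The process $W$ is bounded up to $T_r=\tau_r(z_1)\wedge\tau_r(z_2)$. Hence
$$W_0=\E\,W_{T_r}+\E\langle M_1,M_2\rangle_{T_r}.$$
As $r\to0$ we have $T_r\to\infty$, and $\E|W_{T_r}|\le C'\E\,A_{T_r}\to0$ by dominated convergence. Thus the covariance kernel equals $W_0$ almost everywhere. Adding the product of the means, we obtain $N_0$.
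\end{proof}

\section{Signed loop counts}

We now show that the field \eqref{eq: def} is the limit of the loop counts. The conditional mean of $X_\ve(z)$ is only H\"older continuous in the angle, with exponent $\beta$, so Lemma~\ref{bracket} does not apply to it. We prove a substitute, which holds in expectation and uses $\beta>1/2$.

\subsection{The conditional mean of a loop count}\label{ss: one point}
In this subsection the constants may also depend on $\psi$.

\begin{lem}\label{u}
There is a continuous function $u$ on $\R\times[0,\pi]$, smooth on $\R\times[0,\pi)$, such that
$$\pa_su+\LL u=0,\qquad \pa_\theta u(s,0)=0,\qquad u(s,\pi)+u(s,0)=-\psi(s).$$
Moreover, with $\tilde u=u-\ee^{\Delta s}\cos\theta$,
\begin{equation}\label{eq: u bounds}
|u|+\sin^{1-\beta}\theta\,|\pa_\theta u|\le C\ee^{-s},\qquad
|\tilde u|+\sin^{1-\beta}\theta\,|\pa_\theta\tilde u|\le C\ee^{s}.
\end{equation}
\end{lem}

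\begin{proof}
For complex $\lambda$ let $\varrho^2=(1-4/\kappa)^2+8\lambda/\kappa$ and
$$v_\lambda(\theta)={}_2F_1\Big(1-\frac4\kappa+\varrho,\,1-\frac4\kappa-\varrho;\,\frac32-\frac4\kappa;\,\sin^2\frac\theta2\Big).$$
This function is entire in $\lambda$ and solves $\LL v_\lambda=-\lambda v_\lambda$ with $v_\lambda(0)=1$ and $v_\lambda'(0)=0$. We have $v_\Delta=\cos\theta$, and Gauss's formula gives
$$v_\lambda(\pi)=-\frac{\cos\pi\varrho}{\cos(4\pi/\kappa)} .$$
The zeros of $1+v_\lambda(\pi)$ correspond to $\varrho\in\pm4/\kappa+2\mathbb Z$. They are real and simple, and the first three are $\alpha<\Delta<\alpha+2+\kappa/2$. So only $\alpha$ and $\Delta$ lie in the strip $|\Re\lambda|\le1$. Also,
\begin{equation}\label{eq: residue}
\pa_\lambda v_\lambda(\pi)\big|_{\lambda=\Delta}=-\frac{2\pi}{\kappa-2}\tan\frac{4\pi}\kappa .
\end{equation}

Next we bound $R_\lambda=v_\lambda/(1+v_\lambda(\pi))$. Put $\omega=\sin^{1-\beta}\theta$. The differential equation gives
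\begin{equation}\label{eq: Volterra}
\frac\kappa8\,\omega(\theta)v_\lambda'(\theta)=-\lambda\int_0^\theta\omega v_\lambda .
\end{equation}
If we multiply the differential equation by $\omega\overline{v_\lambda}$ and integrate by parts, we get
$$\lambda\int_0^\pi\omega|v_\lambda|^2-\lambda\,\overline{v_\lambda(\pi)}\int_0^\pi\omega v_\lambda=\frac\kappa8\int_0^\pi\omega|v_\lambda'|^2 .$$
Taking imaginary parts, we see that $\|v_\lambda\|_{L^2(\omega)}\le C|v_\lambda(\pi)|$ in the part $|\Im\lambda|\ge1$ of the strip. In this part $|v_\lambda(\pi)|\to\infty$ as $|\lambda|\to\infty$. Together with \eqref{eq: Volterra}, this yields
\begin{equation}\label{eq: R}
|R_\lambda|+\omega|R_\lambda'|\le C(1+|\lambda|)
\end{equation}
there. By continuity, \eqref{eq: R} also holds on the whole lines $\Re\lambda=\pm1$.

The function $\hat\psi(\lambda)=\int\ee^{-\lambda s}\psi(s)\,\dd s$ is entire and decays faster than any power in the strip. We define
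$$u(s,\theta)=-\frac1{2\pi i}\int_{-1-i\infty}^{-1+i\infty}\hat\psi(\lambda)\,\ee^{\lambda s}R_\lambda(\theta)\,\dd\lambda .$$
The equation, the regularity, and the condition at $\theta=0$ are inherited from $v_\lambda$. The last boundary condition follows from $R_\lambda(\pi)+R_\lambda(0)=1$, and the first bound in \eqref{eq: u bounds} follows from \eqref{eq: R}. Now move the contour to $\Re\lambda=1$. By \eqref{eq: psi} and \eqref{eq: residue}, the pole at $\alpha$ contributes nothing and the pole at $\Delta$ contributes $\ee^{\Delta s}\cos\theta$. The remaining integral is $\tilde u$, and \eqref{eq: R} gives the second bound.
\end{proof}

\subsection{A 2-point estimate}
Let
$$k_t(z)=P_t(z)\sin^{\beta-1}\theta_t(z),\qquad k^r_t(z)=k_t(z)\,\one\{r/\ee<\U_t(z)\le r\},$$
with $k_t(z)=0$ if $\sin\theta_t(z)=0$.

\begin{lem}\label{pair}
For every stopping time $T$, every $r>0$, and all $z_1,z_2\in D$, on $\{T<\infty\}$ we have
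$$\E\Big[\int_T^\infty k^r_t(z_1)k^r_t(z_2)\,\dd t\ \Big|\ \FF_T\Big]\le C\min\{1,G_T(z_1,z_2)\}^\beta .$$
For $z_1=z_2$ the right-hand side is read as $C$.
\end{lem}

\begin{proof}
We use the following observation twice. Let $Y\ge0$ be a continuous function of $(\theta_1,\theta_2,G)$ which is smooth where it is positive. Let $\delta_t$ be its drift on $\{Y>0\}$, and $\delta_t=0$ elsewhere. Suppose that, between two stopping times later than $T$, both $Y$ and the integral of the negative part of $\delta$ are bounded by an $\FF_T$-measurable quantity $Y^*$. Then, over this time interval,
\begin{equation}\label{eq: drift}
\E\Big[\int\delta_t\,\dd t\ \Big|\ \FF_T\Big]\le Y^* .
\end{equation}
To see this, take smooth convex functions $\eta_n$, vanishing near $0$, with $0\le\eta_n'\uparrow1$ on $(0,\infty)$. It\^o's formula applies to $\eta_n(Y)$, and the drift of this process is at least $\eta_n'(Y)\delta$. Then let $n\to\infty$.

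First take $Y=\sin^{2\beta}\theta(z)$. By \eqref{eq: L} its drift is at least $ck^2-CP^2$. By \eqref{eq: Hadamard}, $\int P^2\dd t\le1$ over the time interval on which $r/\ee<\U\le r$. So \eqref{eq: drift} proves the lemma for $z_1=z_2$. The case $G_T>1$ follows from the Cauchy-Schwarz inequality.

Now let $G_T\le1$. We put
$$S=s_1s_2,\qquad\gamma=\tanh G,\qquad\xi=S/\gamma,\qquad Y=\gamma^\beta\chi(\xi).$$
Here $\chi$ is a fixed smooth positive function on $(0,\infty)$ which equals $\xi^\beta$ for $\xi\le1/10$ and is constant for $\xi\ge1$. We set $Y=0$ if $S\gamma=0$. Then $Y\le C\min\{S,\gamma\}^\beta\le CG_T^\beta$ after time $T$. The left-hand side of \eqref{eq: cosine} is at least $2$, so
\begin{equation}\label{eq: angles}
c_1c_2\ge1-\xi,\qquad \frac{p_1}{p_2}+\frac{p_2}{p_1}\le2+2\xi,\qquad s_j^2\le2\xi .
\end{equation}

If $\xi\le1/10$, then $Y=S^\beta$. Since $\LL\sin^\beta\theta=-\alpha\sin^\beta\theta$ and $\kappa\beta^2/4=2\alpha\beta$,
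\begin{align*}
\delta&=2\alpha\beta\,c_1c_2\,k_1k_2-\alpha S^\beta(P_1^2+P_2^2)\\
&=\alpha k_1k_2\Big(2\beta c_1c_2-s_1^2\frac{p_1}{p_2}-s_2^2\frac{p_2}{p_1}\Big)\ge\frac{2\alpha}5\,k_1k_2 ,
\end{align*}
where we used \eqref{eq: angles} and $2\beta>1$.

Suppose that $\xi\ge1/10$. Then $k_1k_2\le C\gamma^{\beta-1}P_1P_2$, and we claim that also $|\delta|\le C\gamma^{\beta-1}P_1P_2$. The process $\log\gamma$ has finite variation, with derivative $O(P_1P_2/\gamma)$. This settles the case $\xi\ge1$. If $1/10\le\xi\le1$, then $S\asymp\gamma$, and $p_1\asymp p_2$ by \eqref{eq: angles}. By \eqref{eq: theta}, the drift and the variance rate of $\log S$ are then $O(p_1^2+p_2^2)=O(P_1P_2/\gamma)$, and the claim follows.

In all cases we have obtained
$$k_1k_2\le C\delta+C\gamma^{\beta-1}P_1P_2,\qquad \delta\ge-C\gamma^{\beta-1}P_1P_2 .$$
Finally, by \eqref{eq: Hadamard},
$$\int_T^\infty\gamma^{\beta-1}P_1P_2\,\dd t=\int_0^{G_T}\tanh^{\beta-1}x\,\dd x\le CG_T^\beta ,$$
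and \eqref{eq: drift} completes the proof.
\end{proof}

\begin{lem}\label{Schur}
If $V$ is a simply-connected domain and $A\subseteq V$ is measurable, then
$$\iint_{A\times A}\min\{1,G_V\}^\beta\,\dd z\,\dd w\le C\int_A\U_V^2\,\dd z .$$
\end{lem}

\begin{proof}
The measure $\dd z/\U_V^2$ is a multiple of hyperbolic area. It is enough to show that the kernel is bounded on $L^2$ of this measure, and then to test it against $\U_V^2\one_A$. By conformal invariance we may take $V=\H$. With $y=\Im z$ and $y'=\Im w$,
$$\min\{1,G\}\le2(1-\ee^{-2G})=\frac{8yy'}{|z-\bar w|^2}.$$
We apply Schur's test with the function $\sqrt y$:
$$\int_\H\Big(\frac{yy'}{|z-\bar w|^2}\Big)^\beta\sqrt{y'}\,\frac{\dd w}{y'^2}=C\sqrt y\int_0^\infty t^{\beta-3/2}(1+t)^{1-2\beta}\,\dd t .$$
The integrals converge because $\beta>1/2$.
\end{proof}

\subsection{Summation over the points}
Different points reach the scale $r$ at different times. We deal with this by the dyadic decomposition from the Rademacher-Menshov theorem.

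\begin{prop}\label{sum}
For all $r>0$,
$$\E\int_0^\infty\Big(\int_Dk_t^r(z)\,\dd z\Big)^2\dd t\le Cr^2|D|\Big(1+\log_+\frac{|D|}{r^2}\Big)^2 .$$
\end{prop}

\begin{proof}
Write $J_t(A)=\int_Ak^r_t\,\dd z$ and $\tau=\tau_r$. Let $T$ be a stopping time, and let $A$ be an $\FF_T$-measurable random subset of $\{\tau\le T\}$. We apply Lemma~\ref{pair}, and then Lemma~\ref{Schur} in each component at time $T$. Since $\U_T\le r$ on $A$, we obtain
\begin{equation}\label{eq: fixed time}
\E\int_T^\infty J_t(A)^2\,\dd t\le Cr^2\,\E|A| .
\end{equation}
With $T=0$, this takes care of the set $\{\tau=0\}$.

If $\tau(z)=t>0$, then $\U_t(z)=r$, and a level set of the conformal radius has zero area. Hence $t\mapsto|\{0<\tau\le t\}|$ is continuous. Let $n\ge1$ be the least integer with $2^n\ge|D|/r^2$. Put $T_0=0$ and $T_{2^n}=\infty$. For $0<j<2^n$ let $T_j$ be the first time at which the above area equals $j2^{-n}|D|$, with $T_j=\infty$ if there is none. The sets
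$$A_j=\{T_{j-1}<\tau\le T_j\},\qquad1\le j\le2^n,$$
partition $\{\tau>0\}$ and have area at most $r^2$. Let $e_i(t)$ be the indicator of $[T_{i-1},T_i)$. Since $k^r_t(z)=0$ for $t<\tau(z)$,
$$J_t(\{\tau>0\})=\sum_je_j(t)J_t(A_j)+\sum_{j<i}e_i(t)J_t(A_j).$$

By the Cauchy-Schwarz inequality, the square of the first sum is at most $r^2\int_D(k^r_t)^2\,\dd z$. By Lemma~\ref{pair}, its squared norm in $L^2(\dd t\,\dd\P)$ is at most $Cr^2|D|$.

For each pair $j<i$ there is a unique dyadic block of indices whose left half contains $j$ and whose right half contains $i$. We group the second sum according to the $n$ possible lengths of this block. Blocks of the same length contribute functions with disjoint supports in time. To each block we apply \eqref{eq: fixed time}, where $A$ is the union of the sets $A_j$ over the left half and $T$ is the time between the two halves. For a given length these sets $A$ are disjoint, so each of the $n$ groups has squared norm at most $Cr^2|D|$. The proposition follows from the triangle inequality.
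\end{proof}

\subsection{Proof of Theorem~\ref{main: field}}
Fix $z$ and $\ve$, and let $s(t)=\log(\ve/\U_t(z))$. Put $\vartheta_t=\theta_t(z)$ when $\sigma_t(z)=1$, and $\vartheta_t=\pi-\theta_t(z)$ when $\sigma_t(z)=-1$. The sign changes when $\vartheta$ reaches $\pi$, and $\vartheta$ then restarts from $0$. Let $t_1<t_2<\cdots$ be the times of these changes, and consider
$$L_t=\sum_{t_k\le t}\sigma_k\,\psi(s(t_k))+\sigma_t\,u(s(t),\vartheta_t).$$
By the last boundary condition in Lemma~\ref{u}, $L$ is continuous at each $t_k$. Between these times It\^o's formula gives
$$\dd L_t=-\frac{\sqrt\kappa}2\,(\pa_\theta u)(s(t),\vartheta_t)\,P_t(z)\,\dd B_t .$$
By \eqref{eq: u bounds} and Lemma~\ref{pair} with $z_1=z_2$, the process $L$ is a martingale which is bounded in $L^2$, uniformly in $z$. As $t\to\infty$ we have $s(t)\to\infty$, so $L_\infty=\ve^\Delta X_\ve(z)$ by fact (b) of Subsection~\ref{ss: explorations}. Since $\sigma\cos\vartheta=\cos\theta$, it follows from \eqref{eq: u bounds} that
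$$\E\,X_\ve(z)=\ve^{-\Delta}L_0=M(z)+O\big(\ve^{1-\Delta}/\U(z)\big).$$
This proves (a).

By the stochastic Fubini theorem,
$$X_\ve(f)-\E\,X_\ve(f)-\EE^\circ_\ve(f)=-\frac{\sqrt\kappa}2\,\ve^{-\Delta}\int_0^\infty\Big(\int_Df\,q_t\,P_t\,\dd z\Big)\dd B_t ,$$
where $q_t=(\pa_\theta\tilde u)(s(t),\vartheta_t)$ if $\U_t>\ve$, and $q_t=(\pa_\theta u)(s(t),\vartheta_t)$ otherwise. The bounds \eqref{eq: u bounds} give
$$|q_t|\,P_t\le C\sum_{j\in\mathbb Z}\ee^{-|j|}\,k_t^{r_j},\qquad r_j=\ve\ee^j ,$$
and only the terms with $r_j\le\ee|D|^{1/2}$ can be non-zero. By Proposition~\ref{sum}, the $L^2$ norm of the stochastic integral, including its prefactor, is at most
$$C_D\|f\|_\infty\,\ve^{-\Delta}\sum_{r_j\le\ee|D|^{1/2}}\ee^{-|j|}\,r_j\,(1+|\log r_j|)\le C_D\|f\|_\infty\,\ve^{1-\Delta}\log^2(1/\ve).$$
Together with \eqref{eq: split}, this proves (b). In particular, $\EE^\circ(f)$ is a function of the loops alone, because $X_\ve(f)$ is.

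For (c), expand $\EE^\circ$ in the trigonometric basis of a square containing $\overline D$. Since $\E\,\EE^\circ(f)^2\le C_D\|f\|_\infty^2$, the coefficients have bounded second moments, and the series converges almost surely in the Sobolev space $H^{-2}$. Finally, a conformal map $\phi$ carries an exploration to an exploration. It preserves $B$, $\theta$, and $P$, and it multiplies $\U^{-\Delta}\dd z$ by $|\phi'|^{2-\Delta}$. Hence the integrands in \eqref{eq: def} for $\tilde f$ and for $f$ coincide. \qed

\section{Connection to the theory of massive SLE}

In this section we estimate the partition function from both sides and derive the properties of the massive ensembles. The lower bound uses the fact that the integrand in \eqref{eq: dM} is non-negative. The same estimate shows what happens when $\kappa\ge16/3$.

\subsection{A lower bound for the bracket}
In this subsection $4<\kappa<8$. Let
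$$K_r(t)=\int_D\sin\theta_t\,P_t\,\one\{r\ee^{-3}<\U_t\le r\}\,\dd z\le I_r(t).$$
By Lemma~\ref{bracket}, the integral $\int K_r^2\,\dd t$ is bounded. So for each $\mu\in\R$ there is a probability measure $\Q$, equivalent to $\P$, under which $B$ has drift $\mu K_r$.

\begin{lem}\label{lower}
There are $\mu_0,c>0$, depending only on $\kappa$, with the following property. If $|\mu|\le\mu_0r^{-2}$ and the set $D^r=\{\U_0\ge r\}$ has area at least $|D|/2$, then
$$\E_\Q\int_0^\infty K_r^2\,\dd t\ge cr^2|D| .$$
\end{lem}

\begin{proof}
Let $\Lambda(z)$ be the time interval on which $r\ee^{-2}\le\U_t(z)\le r\ee^{-1}$. Suppose that $t\in\Lambda(z)$. By Koebe's theorem, $r\ee^{-3}<\U_t\le r$ in a disc of radius $cr$ about $z$. By Harnack's inequality for $P$, $\theta$, and $\pi-\theta$, the function $P\sin\theta$ is comparable to its value at $z$ in this disc. Hence $K_r(t)\ge cr^2P_t(z)\sin\theta_t(z)$. We multiply by $P_t(z)\sin\theta_t(z)$ and integrate over $t\in\Lambda(z)$ and $z\in D^r$ to get
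$$\E_\Q\int_0^\infty K_r^2\,\dd t\ge cr^2\int_{D^r}\ell(z)\,\dd z,\qquad \ell(z)=\E_\Q\int_{\Lambda(z)}\sin^2\theta_t\,P_t^2\,\dd t .$$

For $z\in D^r$ we have $\int_{\Lambda(z)}P_t^2\,\dd t=1$. By \eqref{eq: L},
$$\LL\sin^2\theta=\frac{3\kappa-8}4-(\kappa-2)\sin^2\theta .$$
The increment of $\sin^2\theta$ over $\Lambda(z)$ is at most $1$. It\^o's formula under $\Q$ therefore gives
$$(\kappa-2)\,\ell(z)\ge\frac{3(\kappa-4)}4-\frac{\sqrt\kappa}2\,|\mu|\,\E_\Q\int_{\Lambda(z)}P_t(z)K_r(t)\,\dd t .$$
By Lemma~\ref{bracket}, the integral of the last term over $D^r$ is at most
$$C|\mu|\,\E_\Q\int I_r^2\,\dd t\le C\mu_0|D| .$$
Since $\kappa>4$, it remains to take $\mu_0$ small.
\end{proof}

\subsection{The partition function}

\begin{proof}[Proof of Theorem~\ref{main: Z}]
By \eqref{eq: split} and the exponential martingale inequality, for every $r>0$
$$\log Z_D(m)\le2\|m\|_\infty r^{-\Delta}|D|+C\|m\|_\infty^2r^{2-2\Delta}|D| .$$
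The choice $r=\|m\|_\infty^{-\nu}$ gives the upper bound.

Now let $m$ be a constant. Choose $r$, and $\mu$ with the sign of $m$, so that
$$|\mu|=\mu_0r^{-2}=\frac{\sqrt\kappa}2\,|m|\,r^{-\Delta}.$$
Then $r\asymp|m|^{-\nu}$, so Lemma~\ref{lower} applies when $|m|$ is large. The relative entropy of $\Q$ with respect to $\P$ is $\frac12\mu^2\E_\Q\int K_r^2\,\dd t$, and $h_t(1)\ge\frac{\sqrt\kappa}2r^{-\Delta}K_r(t)$. By Jensen's inequality,
\begin{align*}
\log Z_D(m)&\ge m\mu\,\E_\Q\int_0^\infty h_t(1)K_r\,\dd t-\frac{\mu^2}2\,\E_\Q\int_0^\infty K_r^2\,\dd t\\
&\ge\frac{\mu^2}2\,\E_\Q\int_0^\infty K_r^2\,\dd t\ge cr^{-2}|D| .\qedhere
\end{align*}
\end{proof}

\subsection{The massive ensembles}

\begin{proof}[Proof of Theorem~\ref{main: massive}]
Part (a) follows from Theorem~\ref{main: Z} applied to the multiples of $m$. Part (b) follows from Theorem~\ref{main: field}(c), since $2-\Delta=1/\nu$.

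For (c), let $T$ be the stopping time. By Proposition~\ref{Markov}, the density of $\P^m_D$ is the product of an $\FF_T$-measurable factor and
$$\exp\sum_V\EE^\circ_V(m|_V).$$
Under $\P_D$ and given $\FF_T$, the configurations in the domains $V$ are independent with laws $\P_V$. By Theorem~\ref{main: field}, $\EE^\circ_V$ is a function of the configuration in $V$. For any finite collection of components, the terms belonging to the other components are conditionally independent of it and cancel on normalization. Hence the conditional law of this collection under $\P^m_D$ is the product of the laws $\P_V^{m|_V}$.
\end{proof}

\begin{rmk*}
The perturbation does change the law of the chord. Let $m\ge0$ be non-zero on a set of positive area, and let $T>0$ be a fixed time in an initial chordal stage. Then $B_T$ is a function of the chord, and by \eqref{eq: def}
$$\frac{\dd}{\dd\lambda}\Big|_{\lambda=0}\E^{\lambda m}_D\,B_T=\E\int_0^Th_t(m)\,\dd t>0 .$$
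On the other hand, by Theorem~\ref{main: massive}(a), massive SLE has every almost sure property of $\SLE(\kappa)$.
\end{rmk*}

\subsection{The Ising threshold}
The approximations $\EE^\circ_r$ make sense for all $4<\kappa<8$.

\begin{prop}\label{threshold}
If $16/3\le\kappa<8$, then $\E\,\EE^\circ_r(1)^2\to\infty$ as $r\to0$. The divergence is at least of order $\log(1/r)$ for $\kappa=16/3$, and at least of order $r^{2-2\Delta}$ for $\kappa>16/3$.
\end{prop}

\begin{proof}
Let $\rho$ run over the numbers $\ee^{-3j}$ with $\rho\ge\ee^3r$ and $|D^\rho|\ge|D|/2$. The integrand of $\EE^\circ_r(1)$ is at least $\frac{\sqrt\kappa}2\sum_\rho\rho^{-\Delta}K_\rho$, and all the terms are non-negative. By Lemma~\ref{lower} with $\mu=0$,
$$\E\,\EE^\circ_r(1)^2\ge c\,|D|\sum_\rho\rho^{2-2\Delta}.$$
The proposition follows because $\Delta\ge1$, with equality only for $\kappa=16/3$.
\end{proof}

The value $\kappa=16/3$ corresponds to the Ising model, so this threshold agrees with the singularity found in \cite{GK}.

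\end{document}
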